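\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{coro}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{question}[teo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\wcF}{\widetilde{\mathcal F}}
\newcommand{\wcG}{\widetilde{\mathcal G}}
\newcommand{\mt}{\widetilde M}
\newcommand{\Stab}{\mathrm{Stab}}

\title[Transverse foliations with Hausdorff intersection]{Transverse foliations with Hausdorff intersection\\ \footnotesize Quasigeodesic leaves without hyperbolicity, and Anosov flows}
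\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider two transverse Reebless foliations of a closed 3-manifold with non-solvable fundamental group, and assume that their intersection $\cG$ has Hausdorff leaf space in the universal cover. Fenley and Potrie proved that $\cG$ is leafwise quasigeodesic if all two dimensional leaves are Gromov hyperbolic. We remove this hypothesis. When there are no compact leaves we also classify such pairs: up to a finite cover, they are exactly the blow-ups of the weak foliations of topological Anosov flows. An example with a torus leaf shows that this restriction is needed, and answers a question of Fenley and Potrie.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the one dimensional foliation $\cG=\cF_1\cap\cF_2$ cut out by two transverse Reebless foliations of a closed 3-manifold $M$, a subject initiated in \cite{Th,MT}. The model is the pair of weak foliations of an Anosov flow. There $\cG$ has two properties of rather different nature. Its lift $\wcG$ to the universal cover $\mt$ has Hausdorff leaf space \cite{Ba,Fe}. It is also \emph{leafwise quasigeodesic}: for some $k$, an arc of $\wcG$ with endpoints $x,y$ in a leaf $L$ of $\wcF_1$ or $\wcF_2$ has length at most $k\,d_L(x,y)+k$.

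Fenley and Potrie \cite[Theorem 1.1]{FP1} showed that these properties are equivalent when $\pi_1(M)$ is not solvable and both foliations have Gromov hyperbolic leaves. The condition on $\pi_1(M)$ cannot be dropped \cite[\S 6]{FP1}. Our first result is that the condition on the leaves can. We write $\cG_L$ for the restriction of $\wcG$ to $L$.

\begin{teo}\label{teo.qg}
Let $\cF_1,\cF_2$ be transverse Reebless foliations of a closed 3-manifold with non-solvable fundamental group. Then $\cG$ is leafwise quasigeodesic if and only if $\cG_L$ has Hausdorff leaf space for every leaf $L$ of $\wcF_1$ and $\wcF_2$.
\end{teo}

Our second result strengthens the conclusion to a classification. We call $(\cF_1,\cF_2)$ a \emph{blow-up} of a topological Anosov flow $\psi$ on $M$ if there is a continuous surjection $h:M\to M$, homotopic to the identity, with the following properties. Its fibers are points, arcs or disks. Its lift maps leaves of $\wcF_1$ onto weak stable leaves, leaves of $\wcF_2$ onto weak unstable leaves, and each leaf of $\wcG$ homeomorphically onto an orbit.

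\begin{teo}\label{teo.anosov}
Let $\cF_1,\cF_2$ be transverse, transversely orientable foliations without compact leaves of a closed orientable 3-manifold with non-solvable fundamental group. The following are equivalent:
\begin{enumerate}
\item $\wcG$ has Hausdorff leaf space;
\item $\cG$ is leafwise quasigeodesic;
\item $(\cF_1,\cF_2)$ is a blow-up of a topological Anosov flow.
\end{enumerate}
If they hold, then both foliations have Gromov hyperbolic leaves.
\end{teo}

One closed leaf of $\cG$ was found in \cite[Corollary 1.2]{FP1}, and \cite[Remark 9.2]{FP1} raises the possibility of finding infinitely many.

\begin{coro}\label{coro.main}
Under the equivalent conditions of Theorem \ref{teo.anosov}, $\cG$ has infinitely many closed leaves. If moreover $\cF_1$ and $\cF_2$ are minimal, then $\cG$ is the orbit foliation of a topological Anosov flow, with weak foliations $\cF_1$ and $\cF_2$.
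\end{coro}

An Anosov flow had been obtained from transverse foliations in some special situations: for minimal foliations of unit tangent bundles \cite{FP2}, for pairs of skew $\RR$-covered Anosov foliations with conjugate actions on their leaf spaces \cite{BaFP}, and for foliations coming from a partially hyperbolic diffeomorphism \cite{BFP}. The general difficulty is to show that the quasigeodesics in a leaf all share an ideal point. Chanda and Fenley \cite{ChF} showed that this can fail for a quasigeodesic subfoliation of a single foliation, so both foliations have to be used.

The later work \cite{FP3} addresses the complementary problem of what happens when the leaf space is not Hausdorff. It also announces a theorem of Fenley, Hammerlindl and Potrie: in the absence of torus leaves, either the intersection is leafwise Hausdorff or it has a generalized Reeb surface. Theorem \ref{teo.anosov} describes the first alternative. We use neither \cite{FP3} nor the announced theorem.

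Finally, \cite[Question 10.7]{FP1} asks whether the intersection can be leafwise Hausdorff when exactly one of the foliations has Gromov hyperbolic leaves. It can, even with non-solvable fundamental group. So Theorem \ref{teo.qg} covers new pairs, and compact leaves must be excluded in Theorem \ref{teo.anosov}.

\begin{teo}\label{teo.example}
Some closed 3-manifold with non-solvable fundamental group carries transverse Reebless foliations such that $\wcG$ has Hausdorff leaf space, $\cF_1$ has a torus leaf, and $\cF_2$ has Gromov hyperbolic leaves.
\end{teo}

\subsection{Organization of the paper}
Circles at infinity are not available here, and we replace them by a counting argument. After the background in \S\ref{s.fol}, the steps are these.

$-$ \textbf{Closed leaves} $-$ Every minimal set is a compact leaf or contains a closed leaf of $\cG$ (\S\ref{s.closed}). This step relies on \cite[Corollary 1.2]{FP1}.

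$-$ \textbf{Gates and traps} $-$ Near each minimal set there are transversals of one of two kinds: either the rays of $\wcG$ leaving their lifts overlap boundedly, or the leaves crossing them are quasigeodesics (\S\ref{s.gates}).

$-$ \textbf{Quasigeodesic property} $-$ A shortcut of a long arc of $\wcG$ must cross many such rays, so it is long (\S\ref{s.qg}).

$-$ \textbf{Stable and unstable arcs} $-$ Without compact leaves, $\wcG$ is forward bounded in one foliation and backward bounded in the other (\S\ref{s.stable}).

$-$ \textbf{Collapsing} $-$ Identifying leaves which are bounded in both directions gives the Anosov flow (\S\ref{s.collapse}).

The example is built in \S\ref{s.example}.

\section{Foliations and the orbit space}\label{s.fol}

\subsection{Conventions and quoted results}
As in \cite{FP1}, foliations are of class $C^{0,1+}$, and $M$ is covered by \emph{product boxes} which trivialize both foliations. By the theorems of Novikov and Palmeira \cite{CC}, $\mt\cong\RR^3$, the leaves of $\wcF_i$ are properly embedded planes, and a transversal to $\wcF_i$ meets each of them at most once.

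Let $\Gamma=\pi_1(M)$ and let $\pi:\mt\to M$ be the projection. Since $M$ is aspherical, $\Gamma$ is torsion free, and it is solvable if it is virtually solvable \cite{AFW}. We may therefore pass to a finite cover, and we assume that $M$ is oriented and both foliations are transversely oriented. Fix a Riemannian metric, with distance $d$ in $\mt$ and path distance $d_L$ in a leaf $L$. Let $\phi$ be a unit speed flow along $\wcG$. We refer to the leaves of $\cG$ and $\wcG$ as \emph{orbits}.

We use the following results.
\begin{enumerate}[label=(\Alph*)]
\item A foliation with no invariant transverse measure has uniformly Gromov hyperbolic leaves (Candel \cite{Ca}; see \cite[\S 2.3]{FP1}).
\item The leaf space of $\wcG$ is Hausdorff if and only if that of every $\cG_L$ is, if and only if there is an increasing function $\rho$, with $\rho(r)\geq r$, such that
\begin{equation}\label{eq.proper}
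d(x,\phi_tx)\le r\ \Longrightarrow\ |t|\le\rho(r).
\end{equation}
See \cite[Propositions 2.4 and 2.7]{FP1}.
\item If $\Gamma$ is not solvable, $\wcG$ has Hausdorff leaf space and both foliations have Gromov hyperbolic leaves, then $\cG$ has a closed leaf \cite[Corollary 1.2]{FP1}.
\item If $\Gamma$ is not solvable, its finitely generated abelian subgroups are quasi-isometrically embedded. Indeed $M$ is irreducible and not flat, Nil or Sol, so $\Gamma$ is hierarchically hyperbolic \cite[Theorem 1]{HRSS}, hence semihyperbolic \cite{HHP}, and \cite[III.$\Gamma$.4]{BH} applies.
\end{enumerate}

A \emph{topological Anosov flow} is a continuous flow without fixed points whose orbit foliation is the intersection of two transverse topological foliations, made respectively of forward and of backward asymptotic orbits, and which is \emph{expansive}: for some $\eps>0$, lifted orbits at Hausdorff distance less than $\eps$ coincide. Such a flow has infinitely many closed orbits, and its lift has Hausdorff orbit space. See \cite{BFP,BM}.

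If $\cG$ is leafwise quasigeodesic, then arcs of $\cG_L$ with converging endpoints have bounded length, so the limits of the endpoints lie in one orbit. This is the easy half of Theorem \ref{teo.qg}. \emph{Unless we say otherwise, from here to the end of \S\ref{s.collapse} we assume that $\Gamma$ is not solvable and that $\wcG$ has Hausdorff leaf space.}

\subsection{The orbit space}
Let $\Theta:\mt\to P$ be the projection to the leaf space of $\wcG$. It is a principal $\RR$-bundle over a Hausdorff surface, so $\mt\cong P\times\RR$ and $P$ is a plane. We think of a point of $P$ also as an orbit in $\mt$. Leaves of $\wcF_1$ and $\wcF_2$ project to \emph{horizontal} and \emph{vertical lines}, which form two transverse oriented foliations of $P$. The lines through $p$ are denoted by $\ell_p$ and $v_p$ respectively. Lines are closed, and a horizontal and a vertical line meet at most once. A point $p$ is \emph{periodic} if its stabilizer is nontrivial. The stabilizer is then generated by an element $g_p$ which translates the orbit forward. For a saturated set $X\subset M$ we write $\wt X$ for its preimage, in $\mt$ or in $P$.

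An \emph{arc} is a compact interval $J$ of a line, and its \emph{band} is $\Theta^{-1}(J)$. Arcs \emph{converge} if their endpoints do. A \emph{rectangle} is a compact subset of $P$ which is a product $I\times V$ of a horizontal and a vertical arc, compatibly with the foliations. Its horizontal and vertical arcs are the sets $I\times\{*\}$ and $\{*\}\times V$. Arcs and rectangles may be degenerate, and each lies in the interior of a larger rectangle. Two arcs are \emph{parallel} if they are opposite sides of a rectangle. The two \emph{half-leaves} at $x\in L$ are the components of the complement in $L$ of the orbit of $x$.

All statements up to \S\ref{ss.flat} remain valid after exchanging the foliations or reversing time.

\subsection{Widths}
If the band of $J$ lies in the leaf $L$ and contains $x$, the \emph{width} of $J$ at $x$ is
$$w(x,J)=\max_{q\in J}d_L(x,q).$$
The maximum is attained at an endpoint of $J$, and $w$ is $1$-Lipschitz in $x$ for $d_L$.

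\begin{lema}\label{l.width}
\begin{enumerate}
\item The width is continuous in $(x,J)$. If $x_n\to x$ and $w(x_n,J_n)$ is bounded, then a subsequence of $J_n$ converges to an arc.
\item For each $r$ there is $t_0$ with the following property. If $d_L(x,y)\le r$, $d_L(\phi_tx,\phi_sy)\le r$ and $|t|\ge t_0$, then $s$ and $t$ have the same sign. Also $|t|\le\rho(|s|+2r)$.
\item If $w(\phi_tx,J)\le r$ for all $t\ge0$ and $y$ is a point of the band with $d_L(x,y)\le r$, then $w(\phi_sy,J)\le 2r+\rho(2r+1)$ for all $s\ge 0$. The forward rays of $x$ and $y$ are at finite Hausdorff distance.
\end{enumerate}
\end{lema}

\begin{proof}
A path in a leaf lifts to nearby leaves with nearly the same length. Conversely, leafwise paths of length at most $r$ starting at $x_n$ subconverge to a leafwise path of length at most $r$ starting at $x$. Since $P$ is Hausdorff and a leaf meets a box in at most one plaque, (i) follows.

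In (ii) the last inequality is \eqref{eq.proper}, and so is the case where $x,y$ lie in one orbit. Otherwise the two orbits bound a band. For large $|t|$ the $d_L$-balls of radius $r$ about $x$ and $\phi_tx$ are disjoint, and each contains a path crossing the band. Disjoint crossings occur in the same order on both boundary orbits. Their endpoints differ from $x,y$ and from $\phi_tx,\phi_sy$ by flow times at most $\rho(2r)$, while $|t|$ and $|s|$ are large. This proves (ii).

For (iii) choose $\phi_{s_n}y$ within $r$ of $\phi_nx$, with $s_0=0$. Then $|s_{n+1}-s_n|\le\rho(2r+1)$, and $s_n\to+\infty$ by (ii).
\end{proof}

\begin{lema}\label{l.room}
For each $R$ there is $R'$ such that each half-leaf at any $x\in L$ contains a $d_L$-ball of radius $R$ lying within $d_L$-distance $R'$ of $x$.
\end{lema}

\begin{proof}
Join the forward ray of $x$ to the backward ray, through the given half-leaf, by a path at $d_L$-distance greater than $R+\rho(2R)$ from $x$. By \eqref{eq.proper} no point of the path is within $R$ of both rays. By connectedness some point $z$ is within $R$ of neither. The distance from $z$ to the orbit of $x$ is a width, so this situation persists near $x$. Compactness of $M$ gives $R'$.
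\end{proof}

The next lemma is a variant of the pushing property of \cite[\S 4]{FP1}.

\begin{lema}\label{l.slide}
Let $J$ be an arc, and let $v$ be an interval of a transverse line which meets $J$. Suppose that the arcs parallel to $J$ which meet $v$ have width at most $r$ everywhere. Then every point of $\overline v$ lies on an arc parallel to $J$. If the bound holds for all arcs parallel to $J$, then the lines crossing $J$ fill a \emph{strip}, that is, a closed subset of $P$ which is a product $J\times\RR$.
\end{lema}

\begin{proof}
Lying on an arc parallel to $J$ is an open condition along $v$. Let $J_n$ be parallel to $J$, of width at most $r$, and containing points $p_n\to p$. By Lemma \ref{l.width} a subsequence converges to an arc through $p$. Its ends lie on the transverse lines through the ends of $J$, because lines are closed. A rectangle around it shows that it is parallel to $J_n$ for large $n$. Both statements follow.
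\end{proof}

\section{Closed leaves in minimal sets}\label{s.closed}

Call a minimal set \emph{nontrivial} if it is not a compact leaf. Its leaves are then non-compact, and it has no isolated points on open transversals. The goal of this section is:

\begin{prop}\label{p.closed}
Every nontrivial minimal set of $\cF_1$ contains a closed orbit.
\end{prop}

Both lemmas below are used again in \S\ref{ss.flat}.

\begin{lema}\label{l.measure}
Suppose that $\cF_1$ has an invariant transverse measure with support $Z$, and that $\wt Z$ meets every vertical half-line. Then no leaf of $\wt Z$ has abelian stabilizer.
\end{lema}

\begin{proof}
Vertical lines carry $\Gamma$-invariant Radon measures for which parallel arcs have equal mass. Every open vertical half-line has positive mass, and by compactness of $M$ this mass is bounded below. Applying the bound to its tails, we see that each half-line has infinite mass.

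Fix $m$. Through each $\Theta(x)$ there is a vertical arc whose two open halves have mass greater than $m$. By compactness it can be chosen with bounded width at $x$. It contains every vertical arc through $\Theta(x)$ of mass at most $m$, so such arcs have uniformly bounded width. By Lemma \ref{l.slide} every vertical arc spans a strip. Hence two vertical lines which meet a common horizontal line meet the same horizontal lines. As $P$ is connected, every vertical line meets every horizontal line.

Thus the leaf space of $\wcF_1$ is a line, on which $\Gamma$ preserves the orientation and a Radon measure. The signed mass $\chi(\gamma)$ of the half-open interval between $y$ and $\gamma y$ does not depend on $y$, and defines a homomorphism $\chi:\Gamma\to\RR$. If $\chi(\gamma)=0$ and $\gamma y\ne y$, the open interval between $\gamma^{-1}y$ and $\gamma y$ is null. So $\ker\chi$ fixes every leaf of $\wt Z$. It cannot be abelian, since $\Gamma$ is not solvable.
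\end{proof}

Let $X$ be a nontrivial minimal set of $\cF_1$. Let $\ell=\Theta(L)$ be a \emph{boundary line}, that is, a line of $\wt X$ isolated on one side, say from above. The \emph{gap arc} $V_p$ at $p\in\ell$, if it exists, is the vertical arc from $p$ up to the next point of $\wt X$. Arcs parallel to gap arcs are gap arcs. Compare the following with \cite[\S 8.3]{FP1}.

\begin{lema}\label{l.gap}
\begin{enumerate}
\item For each $\eps>0$, the arc $V_{\Theta(x)}$ exists and has width at most $\eps$ at $x$, for all $x\in L$ projecting outside some compact subset of $L/\Stab(L)$.
\item Suppose that gap arcs exist at all points of all boundary lines, on each isolated side. Then $\wt X$ meets every vertical half-line, and every leaf of $\cF_1$ accumulates on $X$.
\end{enumerate}
\end{lema}

\begin{proof}
Cover $M$ by finitely many compact product boxes. In each box, a plaque of $\pi(L)$ other than the top plaque of $X$ is followed by a next plaque of $X$. The resulting intervals are disjoint, so only finitely many have width greater than $\eps$ somewhere. This gives (i).

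In (ii) the arcs $V_p$, $p\in\ell$, are all parallel, since this holds locally. The function $w(x,V_{\Theta(x)})$ is continuous on $L/\Stab(L)$, and so bounded by (i). By Lemmas \ref{l.width}(iii) and \ref{l.slide} the gap arcs fill a strip, whose interior is the component of $P\setminus\wt X$ above $\ell$. Every component is adjacent to a boundary line, so the first assertion follows. The second follows from (i), as $L/\Stab(L)$ is not compact.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.closed}]
Suppose that $X$ contains no closed orbit. The stabilizer of a line $\ell=\Theta(L)$ of $\wt X$ acts freely on $\ell$, so it is abelian by H\"older's theorem. Being the fundamental group of a non-compact surface, it is trivial or cyclic. Hence each orbit leaves every compact subset of $L/\Stab(L)$, and Lemma \ref{l.gap}(i) shows that Lemma \ref{l.gap}(ii) applies.

An element fixing a point of a gap arc fixes its endpoints. So there are no periodic points at all, and all leaves of both foliations have abelian stabilizer. The support of an invariant transverse measure of $\cF_1$ would contain $X$, against Lemma \ref{l.measure}.

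Suppose that $\cF_2$ has an invariant transverse measure, and let $Y$ be a minimal set in its support. If $Y$ is nontrivial, then $\wt Y$ meets every horizontal half-line, by the argument just given for $X$. If $Y$ is a compact leaf, it meets $X$ and therefore every leaf of $\cF_1$. By compactness $\wt Y$ meets every ball of some fixed radius in a leaf of $\wcF_1$, so by Lemma \ref{l.room} it again meets every horizontal half-line. Both cases contradict Lemma \ref{l.measure}.

By (A) both foliations have Gromov hyperbolic leaves, and (C) gives a closed orbit, a contradiction.
\end{proof}

\section{Gates and traps}\label{s.gates}

From now on a \emph{transversal} is an open arc $\tau\subset M$ which lies in a plaque of $\cF_2$ in a product box and is topologically transverse to $\cG$ there. We write $\wt\tau=\pi^{-1}(\tau)$, and $\hat\tau$ for a single lift. In this section and the next, $L$ denotes a leaf of $\wcF_1$.

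\begin{defi}
A transversal $\tau$ is a \emph{forward gate} if for each $r$ there is $N(r)$ such that, for every $L$ and every ball $B\subset\mt$ of radius $r$, at most $N(r)$ points of $L\cap\wt\tau$ have a forward ray which meets $B$. \emph{Backward gates} are defined with backward rays.

An orbit in $L$ is \emph{$k$-straight} if $d_L(x,\phi_tx)\ge t/k-k$ for all its points $x$ and all $t\ge0$. A transversal $\tau$ is a \emph{trap} if, for some $k$, all orbits meeting $\wt\tau$ are $k$-straight.
\end{defi}

\subsection{Nontrivial minimal sets}
Call a nontrivial minimal set $X$ of $\cF_1$ \emph{flat} if, for every periodic $p\in\wt X$, the element $g_p$ fixes $v_p\cap\wt X$ pointwise. The construction in (i) below is akin to the sawblades of \cite[\S5]{CD}.

\begin{lema}\label{l.periodic}
Let $X$ be a nontrivial minimal set of $\cF_1$. There are a periodic point $p\in\wt X$ and a transversal $\tau$ meeting $X$, with $\Theta(\hat\tau)\subset v_p\setminus\{p\}$, such that:
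\begin{enumerate}
\item If $X$ is not flat, then no orbit meets $\tau$ twice and, possibly after reversing time, $g_p^{-n}q\to p$ for all $q\in\Theta(\hat\tau)$. The forward rays from $\hat\tau$ are asymptotic to the forward ray of $p$, and $\tau$ is a forward gate.
\item If $X$ is flat, then $\tau$ is a trap with endpoints in $X$. The orbits through $\tau\cap X$ are closed and of bounded length. For each $r$, the number of orbits of a leaf $L$ which meet both $\wt\tau$ and a given ball of radius $r$ is at most a constant $N(r)$.
\end{enumerate}
\end{lema}

We call these transversals \emph{periodic gates} and \emph{periodic traps}.

\begin{proof}
(i) Take a periodic $p\in\wt X$ and $q\in v_p\cap\wt X$ moved by $g_p$. Under $g_p$ or its inverse, $q$ converges monotonically to a fixed point in $\wt X$, which we rename $p$. The closed orbit $o=\pi(p)$ then attracts on one side in its leaf of $\cF_2$, in forward time say. Take a short cross-section to $o$ in a thin annulus on that side. Let $\tau$ be a subarc close to $o$ which meets $X$ and is disjoint from its images under the return map. The forward ray of any $y\in\wt\tau$ stays within distance $1$ of a lift of $o$ lying in the $\wcF_2$-leaf of $y$.

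If this ray meets $B$, that lift meets the $1$-neighborhood of $B$, which leaves a bounded number of possibilities. The lift determines a leaf of $\wcF_2$, hence at most one orbit of $L$, hence at most one point $y\in L\cap\wt\tau$. So $\tau$ is a gate.

(ii) Proposition \ref{p.closed} gives a periodic $p\in\wt X$. Choose a short transversal $\tau$ which starts on $\pi(p)$, ends in $X$ and meets $X$. The closure $J$ of $\Theta(\hat\tau)$ is $g_p$-invariant, and the quotient of its band by $g_p$ is a compact annulus. This gives the statement on closed orbits. It also shows that the band lies at bounded distance from $p$, so the count in (i) applies.

Choose a continuous $f$ on the band with $f\circ g_p=f+1$. By \eqref{eq.proper} there is $t_1$ with $|f\circ\phi_{t_1}-f|>1$, and the sign of this difference is constant. By (D), $|f(x)-f(y)|\le Kd(x,y)+K$ for some $K$. So all orbits in the band are $k$-straight for some $k$.
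\end{proof}

\subsection{Compact leaves}
Say that $x\in L$ is \emph{forward $k$-escaping} if
$$d_L(\phi_{-s}x,\phi_tx)\ge t/k-k\qquad\text{for all }s,t\ge0,$$
and \emph{backward $k$-escaping} if the same holds with $s/k-k$ on the right. Points of $k$-straight orbits have both properties.

\begin{lema}\label{l.torus}
A compact leaf $T$ of $\cF_1$ has a neighborhood $U$ such that every point of $U\setminus T$ lies in a gate or a trap and, for some $k$, every point of $\pi^{-1}(U)$ is forward or backward $k$-escaping.
\end{lema}

\begin{proof}
The leaf $T$ is a torus. Fix a lift $\hat T$, with stabilizer $A\cong\ZZ^2$, and the corresponding lift $W$ of a thin closed tubular neighborhood of $T$. Let $\lambda:W\to A\otimes\RR$ be a smooth equivariant map. By (D) it is a quasi-isometry for the distance $d$.

We recall two facts on increasing homeomorphisms of a line. If $a$ and $b$ commute and both have fixed points, then iterating a fixed point of $b$ towards a fixed point of $a$ gives a common fixed point. If $A$ acts and some element has no fixed point, then the translation number is a nonzero homomorphism $\alpha:A\to\RR$, and $|u(bq)-u(q)-\alpha(b)|\le1$ for all $b\in A$ and all $q$, in a suitable global coordinate $u$.

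\smallskip
\emph{The direction of the orbits.} The group $A$ fixes no point of the line $\Theta(\hat T)$, so it has $u$ and $\alpha$ as above. We regard $\alpha$ as a linear form. For $x\in W$, let $u(x)$ be the coordinate of the orbit where the $\wcF_2$-leaf of $x$ meets $\hat T$. Then $u$ is constant on orbits, and $u-\alpha\circ\lambda$ is bounded on $W$. Let $f$ be a linear form independent of $\alpha$. By \eqref{eq.proper} there is $t_1$ such that $|f\lambda(\phi_{t_1}x)-f\lambda(x)|>2$ on $\hat T$, with constant sign. After shrinking $W$, we obtain a vector $e$ spanning $\ker\alpha$ such that along every orbit segment in $W$, for $t\geq0$,
\begin{equation}\label{eq.drift}
\lambda(\phi_tx)-\lambda(x)=c\,e+O(1),\qquad c\ge t/t_1-O(1).
\end{equation}
In particular orbits contained in $W$ are uniformly straight.

Now fix a side of $\hat T$, and let $W^+$ be the corresponding component of $W\setminus\hat T$. If orbits starting close enough to $\hat T$ in $W^+$ never leave $W$, in either direction of time, then the lemma holds on this side, with traps.

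The leaves close to $\hat T$ on this side form an interval $I$, and $A$ acts on its germ at $\hat T$. If both generators fix leaves of $I$ arbitrarily close to $\hat T$, then they have common fixed leaves arbitrarily close to $\hat T$. These cover tori arbitrarily close to $T$, which confine the orbits, and we are done.

\smallskip
\emph{The spiraling case.} Otherwise, after shrinking $I$, some $a\in A$ contracts $I$ to $\hat T$. The line $I_\infty=\bigcup_na^{-n}I$ is $A$-invariant, since $A$ is abelian, and $a$ acts freely on it. Let $\nu$ and $\beta$ be the coordinate and the translation number of this action, with $\nu\to+\infty$ towards $\hat T$. Shrink $W$ so that all leaves meeting $W^+$ belong to $I_\infty$, and put
$$H=\nu-\beta\circ\lambda:W^+\to\RR.$$
Since $|H\circ b-H|\le1$ for $b\in A$, the function $H$ tends uniformly to $+\infty$ near $\hat T$ and is bounded on the outer boundary of $W^+$. Subtract a constant so that $H\le0$ there.

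If $\beta(e)=0$, then by \eqref{eq.drift} the function $H$ changes by a bounded amount along orbit segments in $W^+$. Again orbits close to $\hat T$ never leave $W$.

If $\beta(e)\ne0$, then, possibly after reversing time, there is $K$ with $H(\phi_tx)\ge H(x)+t/K-K$ along segments in $W^+$. So the forward ray of a point with $H>K$ stays in $W^+$. Let $H^+$ be $\max(H,0)$ on $W^+$ and zero elsewhere. It is uniformly Lipschitz on every leaf, because $\nu$ is constant on leaves. Let $H(x)>K$. By distinguishing whether $H^+(\phi_{-s}x)$ exceeds $K$ or not, we get $H^+(\phi_{-s}x)\le H(x)+K$. Therefore
$$H^+(\phi_tx)-H^+(\phi_{-s}x)\ge t/K-2K,$$
and $x$ is forward $k$-escaping for a uniform $k$.

Finally, let $\hat\tau$ be a short transversal with compact closure in $\{H>K\}$. We check that $\tau$ is a forward gate. Boundedly many translates of $W$ meet $B$, so it suffices to count the points $y\in L\cap b\hat\tau$, with $b\in A$, whose forward ray meets $B$. The leaf $L$ determines $\nu(y)$, hence $\beta(b)$ up to bounded error. The ball $B$ determines $u(y)$, hence $\alpha(b)$, up to an error depending only on $r$. As $\alpha$ and $\beta$ are independent, there are boundedly many such $b$. Each $b\hat\tau$ meets $L$ at most once.
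\end{proof}

\section{The quasigeodesic property}\label{s.qg}

Here we prove Theorem \ref{teo.qg}. By symmetry it suffices to treat leaves $L$ of $\wcF_1$.

\begin{lema}\label{l.cover}
There are constants $k,R$ and a finite family of gates and traps, the latter with constant $k$, such that every $x\in\mt$ satisfies one of the following:
\begin{enumerate}
\item $x$ is forward or backward $k$-escaping;
\item each half-leaf at $x$ meets a lift of a member of the family within $d_L$-distance $R$ of $x$.
\end{enumerate}
\end{lema}

\begin{proof}
By compactness it is enough to work near one point $x$. If $\pi(x)$ lies in a compact leaf, use Lemma \ref{l.torus}. Otherwise take a half-leaf at $x$. It contains arbitrarily large balls, whose projections accumulate on an entire leaf, and so on a minimal set $X$. If $X$ is nontrivial, some of these projections cross the transversal given by Lemma \ref{l.periodic}. If $X$ is a compact leaf, they enter the set $U\setminus X$ of Lemma \ref{l.torus}. So the half-leaf crosses a lifted gate or trap, and this persists for nearby points.
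\end{proof}

\begin{prop}\label{p.shortcut}
There is $K$ such that, if $c\subset L$ is an embedded path from $x$ to $\phi_Tx$ which meets the orbit of $x$ only at its ends, then $|T|\le K(|c|+1)$. Here $|c|$ is the length of $c$.
\end{prop}

\begin{proof}
Assume $T>0$. Let $p$ be the orbit of $x$ and $\sigma=\phi_{[0,T]}x$. We may assume that $p$ is not $k$-straight.

The $k$-straight orbits form a closed subset of $\Theta(L)$. Let $q$ be the one nearest to $p$ on the side of $c$, if there is any. If $c$ meets $q$, replace the part of $c$ between its first and last intersections with $q$ by a segment of $q$. Otherwise leave $c$ unchanged. We get an embedded path $c'$ with $|c'|\le(k+1)|c|+k^2$. The interior $D$ of the disk bounded by $\sigma\cup c'$ meets no $k$-straight orbit, and hence no lifted trap of the family.

Let $S$ be the set of points of $D$ lying on lifted gates of the family. Both rays of a point of $S$ must leave $D$. They cannot meet $\sigma$, so they meet $c'$. As $c'$ is covered by at most $|c'|+1$ unit balls, the definition of a gate gives
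$$\#S\le N(|c'|+1)$$
for a constant $N$.

Consider the points $z_j=\phi_jx$ for integers $0\le j\le T$. If $z_j$ is $k$-escaping, then $j$ or $T-j$ is at most $k(|c|+k)$. Suppose that $z_j$ is not $k$-escaping and that $d_L(z_j,c')>\rho(R)$. Then the $d_L$-ball of radius $R$ about $z_j$ misses $c'$, and by \eqref{eq.proper} it meets $p$ only inside $\sigma$. So its part on the side of $c$ lies in $D$, and by Lemma \ref{l.cover} it contains a point of $S$.

Thus the points $z_j$ which are not $k$-escaping are covered by at most $(N+1)(|c'|+1)$ balls of radius $\rho(R)+1$. By \eqref{eq.proper} each such ball contains a bounded number of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo.qg}]
Let $c$ be a shortest path in $L$ from $x$ to $\phi_Tx$. We cut it at points of the orbit of $x$ as follows. From a cut point, go to the last intersection with the orbit within the next unit of length; if there is none, go to the next intersection. Two consecutive pieces have total length greater than $1$, so there are at most $2|c|+2$ pieces. Each has length at most $1$, and then \eqref{eq.proper} applies, or it satisfies the hypothesis of Proposition \ref{p.shortcut}. Summing, $|T|\le K'(|c|+1)$ for a uniform $K'$.
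\end{proof}

\section{Stable and unstable arcs}\label{s.stable}

In this section and the next, \emph{neither foliation has a compact leaf}.

\begin{defi}
An arc $J$ is \emph{stable} if $w(\phi_tx,J)$ is bounded for $t\ge0$, \emph{unstable} if it is bounded for $t\le0$, and \emph{neutral} if it is both.
\end{defi}

By Lemma \ref{l.width}(iii) this does not depend on the point $x$ of the band. Subarcs of stable arcs are stable, and so is the union of two intersecting stable arcs of one line. We will prove:

\begin{prop}\label{p.fan}
Both foliations have Gromov hyperbolic leaves. Possibly after reversing time, every horizontal arc is stable and every vertical arc is unstable.
\end{prop}

\subsection{Convexity of the width}
Every leaf of $\cF_1$ accumulates on a nontrivial minimal set, so it meets a periodic gate or a periodic trap. By compactness, finitely many of these have lifts meeting every leafwise ball of some fixed radius. Fix such a family and call the points of the lifts \emph{marked}. Let $m$ be the number of gates in the family, and let $N(r)$ be the sum of the counting constants of all its members. Applying Lemma \ref{l.room} repeatedly, we get $R_1$ such that for horizontal $J$:
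\begin{equation}\label{eq.marked}
\parbox{0.8\textwidth}{if $w(x,J)>nR_1$, then the band of $J$ contains $n$ marked points, on distinct orbits, within $d_L$-distance $nR_1$ of $x$.}
\end{equation}

\begin{lema}\label{l.lifts}
Let $p$ be periodic and $\gamma\in\Gamma$. Suppose that the forward rays of $p$ and $\gamma p$ are at finite Hausdorff distance. Then $g_p^a=g_{\gamma p}^b$ for some $a,b>0$. If also $\gamma\ell_p=\ell_p$, then $\gamma p=p$.
\end{lema}

\begin{proof}
There are $b_n\to+\infty$ such that the elements $g_{\gamma p}^{-b_n}g_p^n$ lie in a finite set, which gives the first claim. In the second case, the relation $g_p^a=\gamma g_p^b\gamma^{-1}$ holds in $\Stab(\ell_p)$. This group is free, since the leaf is not compact. So a nonzero power of $\gamma$ lies in $\langle g_p\rangle$ and fixes $p$. As $\gamma$ is increasing on $\ell_p$, it fixes $p$.
\end{proof}

\begin{lema}\label{l.once}
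A stable horizontal arc contains at most one orbit meeting the lifts of a given periodic forward gate.
\end{lema}

\begin{proof}
Suppose that $q_1\neq q_2$ are two such orbits. Each $q_i$ is forward asymptotic to a periodic point $p_i\in v_{q_i}$, and $p_2=\gamma p_1$ for some $\gamma$. Note that $p_1\ne p_2$. Lemma \ref{l.lifts} gives a common positive power $g$ of $g_{p_1}$ and $g_{p_2}$, and $g^{-n}q_i\to p_i$. The elements $g^{-n}$ take suitable points of the forward ray of $q_1$ into a compact set, and $[q_1,q_2]$ has bounded width at these points. By Lemma \ref{l.width}(i), $p_1$ and $p_2$ lie on one horizontal line. This contradicts Lemma \ref{l.lifts}.
\end{proof}

\begin{lema}\label{l.convex}
There are functions $\omega,T$ and a constant $C$ such that, for horizontal arcs:
\begin{enumerate}
\item If $w(x,J)\le r$ and $w(\phi_sx,J)\le r$, then $w(\phi_tx,J)\le\omega(r)$ for $0\le t\le s$.
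\item If $J$ is stable and $w(x,J)\le r$, then $w(\phi_tx,J)\le\omega(r)$ for all $t\geq0$. In particular, limits of stable arcs are stable.
\item If $J$ is not stable, $(x_n,J_n)\to(x,J)$ and $t_n\to+\infty$, then $w(\phi_{t_n}x_n,J_n)\to\infty$.
\item Suppose that the band of $J$ meets no lifted trap of the family. If $J$ is stable and $w(x,J)\le r$, then $w(\phi_tx,J)\le C$ for $t\ge T(r)$. If $J$ is neutral, its width is at most $C$ everywhere.
\end{enumerate}
\end{lema}

\begin{proof}
Let $n=N(r)+m+1$, and let $t_0$ be given by Lemma \ref{l.width}(ii) for the constant $\max(r,nR_1)$. Put $\omega(r)=\max(r+t_0,nR_1)$.

For (i) we may assume that $t$ and $s-t$ are at least $t_0$. If $w(\phi_tx,J)>nR_1$, take $n$ marked points near $\phi_tx$ as in \eqref{eq.marked}. The backward ray of each meets the ball of radius $r$ about $x$, and the forward ray meets the ball of radius $r$ about $\phi_sx$. Hence $n\le N(r)$, which is false. In (ii), the same argument bounds by $N(r)$ the number of these points on traps and backward gates. Lemma \ref{l.once} bounds the number of the others by $m$, and we have a contradiction again.

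If (iii) failed, then (i) would bound the width of $J_n$ during the time $[0,t_n]$ along a subsequence, and $J$ would be stable.

For (iv), suppose that $t\ge t_0$ and $w(\phi_tx,J)>(m+1)R_1$. By \eqref{eq.marked} and Lemma \ref{l.once}, within $(m+1)R_1$ of $\phi_tx$ the band contains a point of a lifted backward gate, whose backward ray meets the ball of radius $r$ about $x$. There are at most $N(r)$ such points, and by \eqref{eq.proper} each accounts for a set of times $t$ of bounded diameter. So the width is at most $(m+1)R_1$ at some time bounded in terms of $r$. By (ii) it is at most $C=\omega((m+1)R_1)$ afterwards. For a neutral arc, apply this starting far in the past.
\end{proof}

\subsection{Pushing stable arcs}
This is where the two foliations interact.

\begin{lema}\label{l.three}
If all horizontal arcs of a rectangle are stable and one vertical arc $V_0$ is stable, then every vertical arc $V_1$ of the rectangle is stable.
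\end{lema}

\begin{proof}
Choose a section of $\Theta$ over $V_0$. By Lemma \ref{l.convex}(ii) there is $r$ such that, at every point in the future of this section, both $V_0$ and the horizontal arc of the rectangle have width at most $r$. So, arbitrarily far in the future, the band of $V_0$ is crossed by a path of length at most $r$.

Choose $\delta>0$ such that, if $d(x,x')\le\delta$ and $z$ is within leafwise distance $r$ of $x$ in $\wcF_1$, then the $\wcF_1$-leaf of $x'$ crosses a product box containing $z$. Subdivide the crossing path by points $x_0,\dots,x_n$ at consecutive distances at most $\delta$, with $n\le r/\delta+1$. In the $\wcF_1$-leaf of $x_i$ choose a point $z_i$ of the band of $V_1$ within distance $r$ of $x_i$.

The $\wcF_1$-leaf of $x_{i+1}$ meets the $\wcF_2$-plaque of $z_i$. The intersection lies in the orbit of $z_{i+1}$, at a bounded flow time from $z_{i+1}$ by \eqref{eq.proper}. Hence $z_i$ and $z_{i+1}$ are boundedly close in their $\wcF_2$-leaf, and $w(z_0,V_1)$ is bounded independently of the path. By Lemma \ref{l.width}(ii), $z_0$ can be taken arbitrarily far in the future. So $V_1$ is stable by Lemma \ref{l.convex}(iii).
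\end{proof}

\begin{lema}\label{l.key}
If no vertical arc of a rectangle is stable, then all its horizontal arcs are stable.
\end{lema}

\begin{proof}
Suppose that a horizontal arc $J$ of the rectangle is not stable. Each $q\in J$ divides its vertical arc in an upper and a lower part, one of which is not stable. Not being stable is an open condition. Also, only finitely many orbits of $J$ meet lifted traps of the family. Subdividing $J$ and keeping a piece which is not stable, we may assume that the interior of its band meets no such trap, and that the upper part $V_q^+$, say, is not stable for any $q\in J$. Take a section $s$ of $\Theta$ over $J$, and a bound $r$ for the widths of $J$ and $V_q^+$ at $s(q)$.

By Lemmas \ref{l.convex}(iii) and \ref{l.room}, the interior of the band contains leafwise balls $B_n$ of radius $n$, centered at points $z_n=\phi_{t_n}s(q_n)$ with $t_n\to+\infty$. Choose $\gamma_n\in\Gamma$ such that, along a subsequence, $\gamma_nz_n$ converges to a point of a leaf $L_\infty$. This leaf meets no lifted trap of the family.

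\smallskip
\emph{Claim. The arcs of $\Theta(L_\infty)$, and the vertical arcs going up from it, are unstable.}

Let $K$ be such an arc, starting at the orbit of $y\in L_\infty$. Take $y_n\in B_n$ at bounded leafwise distance from $z_n$ with $\gamma_ny_n\to y$. Then $y_n=\phi_{t_n'}s(q_n')$ with $t_n'\to+\infty$. Take arcs $K_n$ starting at $q_n'$ with $\gamma_nK_n\to K$, so that $w(y_n,K_n)$ is bounded. If $K$ is horizontal, then $K_n\subset J$ for large $n$, because $B_n$ lies in the band. If $K$ is vertical, then $K_n\subset V^+_{q_n'}$ for large $n$, because $w(y_n,V^+_{q_n'})\to\infty$ by Lemma \ref{l.convex}(iii). In both cases $w(\phi_{-t_n'}y_n,K_n)\le r$. Lemma \ref{l.convex}(i) bounds the width at intermediate times, and the claim follows in the limit.

\smallskip
Let $X$ be a minimal set in the closure of $\pi(L_\infty)$. It meets no trap of the family, so it meets a periodic gate. It then contains the closed orbit of that gate, and is not flat.

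On the other hand, the claim passes to all lines of $\wt X$, since limits of unstable arcs are unstable. Let $p\in\wt X$ be periodic, and suppose that $\gamma\ell_p$ crosses $v_p$ at $q$. Both $[p,q]$ and $[q,\gamma p]$ are unstable, so the backward rays of $p$ and $\gamma p$ are at finite Hausdorff distance. By Lemma \ref{l.lifts} a nonzero power of $g_p$ fixes $\gamma p$, hence $\gamma\ell_p$, hence $q$. So $g_p$ fixes $q$. Such points $q$ are dense in $v_p\cap\wt X$ by minimality. Thus $X$ is flat, a contradiction.
\end{proof}

\begin{prop}\label{p.parallel}
An arc parallel to a stable arc is stable. In any rectangle, either all horizontal arcs or all vertical arcs are stable. The same statements hold for unstable arcs.
\end{prop}

\begin{proof}
In a rectangle $I\times V$, the set $S\subset I$ of points whose vertical arc is stable is closed. If $S$ is neither empty nor all of $I$, there is an interval $[a,b]\subset I$ which meets $S$ in exactly one endpoint, say $a$. By Lemma \ref{l.key} the horizontal arcs over $[a',b]$ are stable for $a<a'<b$, and so are their limits over $[a,b]$. Lemma \ref{l.three} gives $b\in S$, which is false. So $S$ is $I$ or empty, and in the latter case Lemma \ref{l.key} applies. The remaining statements follow by symmetry.
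\end{proof}

\subsection{There are no flat minimal sets}\label{ss.flat}

\begin{prop}\label{p.noflat}
No minimal set of $\cF_1$ is flat.
\end{prop}

\begin{proof}
Suppose that $X$ is flat. We will contradict Lemma \ref{l.measure}.

The set $X$ meets no periodic gate. An arc contains finitely many orbits meeting lifted traps of the family, so by \eqref{eq.marked} every horizontal arc in $\wt X$ is neutral. Let $\ell=\Theta(L)$ be a line of $\wt X$. By minimality and Lemma \ref{l.room}, every half-leaf of $L$ crosses a lift of a fixed periodic trap of $X$. So $\ell$ has periodic points of bounded period going to both ends. If $p$ is one of them and $\gamma\in\Stab(\ell)$, then $[p,\gamma p]$ is stable, and $\gamma p=p$ by Lemma \ref{l.lifts}.

Therefore $\Stab(\ell)$ is cyclic, and $\pi(L)$ is a cylinder exhausted by compact annuli with boundaries of bounded length. These annuli form an averaging sequence, so $X$ is the support of an invariant transverse measure \cite{GP}. By Lemma \ref{l.gap}(ii), it remains to show that gap arcs exist at all points of a boundary line $\ell$, isolated from above say.

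By Lemma \ref{l.gap}(i) there are periodic points $a<b$ of $\ell$ such that $V_p$ exists for $p\notin(a,b)$. The horizontal lines through the interior of $V_b$ cross every $V_p$ with $p\ge b$. So their leaves accumulate on $X$, and they lie in no minimal set.

The band of $[a,b]$ projects to a compact annulus $Z$ in a leaf, which meets a transversal in finitely many points. Any periodic trap can therefore be shrunk to a periodic trap of the same minimal set whose closure misses $Z$. Choose the finite family again, using only traps of this kind.

Let $J$ be an arc parallel to $[a,b]$ with an endpoint in the interior of $V_b$. It is neutral by Proposition \ref{p.parallel}. Suppose that $q\in J$ lies in $\Theta(\hat\tau)$ for a lift of a trap $\tau$ of the family. The lower endpoint of $\tau$ lies in a minimal set, whereas the vertical arc from $q$ down to $[a,b]$ meets no lifted minimal set before its lower end. So the closure of $\tau$ meets $Z$, which we excluded.

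By Lemma \ref{l.convex}(iv) all these arcs $J$ have uniformly bounded width. By Lemma \ref{l.slide}, $[a,b]$ and $V_b$ span a rectangle. Its vertical arcs are the missing gap arcs.
\end{proof}

Consequently we can take the families for both foliations to consist of gates only, and \emph{Lemma \ref{l.convex}(iv) holds for all arcs}. By Proposition \ref{p.parallel} and Lemma \ref{l.slide}, every neutral arc spans a strip. Each $p\in P$ lies in a maximal neutral horizontal arc $I_p$ and a maximal neutral vertical arc $I'_p$, which may be degenerate.

\begin{proof}[Proof of Proposition \ref{p.fan}]
A periodic gate is null for any invariant transverse measure, because $\Theta(\hat\tau)$ has infinitely many disjoint translates inside one compact vertical arc. The gates meet every leaf, so there is no such measure, and (A) gives Gromov hyperbolicity.

Long horizontal arcs are not neutral, so we may assume that one is not unstable. The horizontal case of the claim in Lemma \ref{l.key} made no use of vertical arcs. With time reversed, it gives a horizontal line $\ell$ all of whose arcs are stable.

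Let $p\in\ell$ and let $V$ be a vertical arc through $p$. As $I_p$ spans a strip, $I_p$ and $V$ span a rectangle. Enlarge it slightly in the horizontal direction. Its horizontal arc through $p$ is now stable but not neutral, so it is not unstable. By Proposition \ref{p.parallel}, $V$ is unstable.

Thus every vertical line crossing $\ell$ has only unstable arcs. Symmetrically, every horizontal line crossing such a vertical line has only stable arcs. As $P$ is connected, the proposition follows.
\end{proof}

\section{Collapsing and the Anosov flow}\label{s.collapse}

We orient $\phi$ as in Proposition \ref{p.fan}.

\subsection{Collapsing the orbit space}
The arcs $I_p$ and $I_p'$ span a rectangle $Q_p$. Since neutral arcs span strips made of neutral arcs, an arc parallel to a maximal neutral arc is again maximal neutral. So the rectangles $Q_p$ form a $\Gamma$-invariant partition of $P$. Let $\kappa:P\to\overline P$ be the quotient map.

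Inside a rectangle $I\times V$ the partition is the product of partitions of $I$ and $V$ into points and closed intervals. Hence $Q_p$ has arbitrarily small open neighborhoods which are saturated products, and the image of such a neighborhood is a product of two open intervals. It follows that $\kappa$ is proper, and that $\overline P$ is a plane by Moore's theorem. The images of lines form two transverse oriented foliations of $\overline P$. The preimage of an arc of $\overline P$ is a rectangle.

\subsection{Constructing the flow}
We use the space of pairs introduced in \cite{BFM} (see also \cite{BWZ}):
$$\cN=\{(\bar p,\bar q)\in\overline P\times\overline P:\ \bar q\text{ lies strictly to the right of }\bar p\text{ on its horizontal line}\}.$$
A rectangle around $[\bar p,\bar q]$ gives local coordinates $(x_1,x_2,y)$, so $\cN$ is a 3-manifold. It has two transverse foliations, given by fixing the horizontal or the vertical line of $\bar p$. They intersect in the fibers of $(\bar p,\bar q)\mapsto\bar p$.

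Let $C$ be as in Lemma \ref{l.convex}(iv). There is a continuous equivariant map $\eta:\mt\to P$, with $\eta(x)$ to the right of $\Theta(x)$ on its horizontal line, such that $J_x=[\Theta(x),\eta(x)]$ satisfies
\begin{equation}\label{eq.eta}
C<w(x,J_x)\le C_1
\end{equation}
for some $C_1$. Indeed, near any given point one gets the lower bound by pushing $\Theta$ to the right inside a rectangle, with a compactly supported bump function. Take finitely many such maps and all their $\Gamma$-translates, and let $\eta$ be the rightmost value. The upper bound follows by compactness. As $J_x$ is not neutral, we get an equivariant map
$$h_0:\mt\to\cN,\qquad h_0(x)=(\kappa\Theta(x),\kappa\eta(x)).$$

\begin{lema}\label{l.proper}
The map $h_0$ is proper, and it sends each orbit onto a fiber.
\end{lema}

\begin{proof}
Let $p=\Theta(x)$ and let $q\in\ell_p$ lie to the right of $I_p$. The arc $[p,q]$ is stable and not unstable. Its width at $\phi_tx$ is at most $C$ for $t\gg0$ and greater than $C_1$ for $t\ll0$. So $\eta(\phi_tx)$ is to the right of $q$ in the first case and to the left in the second. This proves the second statement.

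Suppose that $h_0(x_n)$ converges. Since $\kappa$ is proper and preimages of arcs are rectangles, a subsequence of $J_{x_n}$ converges to an arc $J$ which is not neutral. Write $x_n=\phi_{t_n}y_n$ with $y_n$ convergent. If a subsequence of $t_n$ tends to $+\infty$, then Lemma \ref{l.convex}(iv) contradicts the lower bound in \eqref{eq.eta}. If one tends to $-\infty$, then Lemma \ref{l.convex}(iii), with time reversed, contradicts the upper bound. So $x_n$ has a convergent subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo.anosov}]
Theorem \ref{teo.qg} and (B) give (i)$\Leftrightarrow$(ii), and Gromov hyperbolicity is in Proposition \ref{p.fan}. We prove (i)$\Rightarrow$(iii).

By Lemma \ref{l.proper}, $\Gamma$ acts properly discontinuously and cocompactly on $\cN$. It acts freely because it is torsion free. The fibers descend to an oriented foliation of the closed manifold $M'=\cN/\Gamma$, which is the orbit foliation of a flow $\psi$ \cite{Wh}. We also write $\psi$ for its lift. Then $\cN$ is a principal $\RR$-bundle over $\overline P$, so $M'$ is aspherical.

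We make $h_0$ injective on orbits by the classical averaging argument (compare \cite{Ba}). Define a continuous $\Gamma$-invariant cocycle $\theta$ by $h_0(\phi_tx)=\psi_{\theta(x,t)}h_0(x)$. By properness and compactness there is $T>0$ such that $\theta(\cdot,T)$ never vanishes. We orient $\psi$ so that it is positive. Put
$$\wt h(x)=\psi_{a(x)}h_0(x),\qquad a(x)=\frac1T\int_0^T\theta(x,s)\,ds.$$
The $\psi$-time from $h_0(x)$ to $\wt h(\phi_tx)$ is $\frac1T\int_t^{t+T}\theta(x,s)\,ds$. Its derivative is $\theta(\phi_tx,T)/T$, which is bounded below by a positive constant. So $\wt h$ is equivariant and proper, and it maps each orbit homeomorphically onto an orbit. Its fibers are homeomorphic to the rectangles $Q_p$.

The induced map $h:M\to M'$ is a homotopy equivalence of closed orientable aspherical 3-manifolds. It is therefore homotopic to a homeomorphism \cite[\S 2.1]{AFW}, which we use to identify $M'$ with $M$. It remains to see that $\psi$ is a topological Anosov flow.

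Let $[p,q]$ be horizontal, $x\in p$ and $t_n\to+\infty$. Choose $\gamma_n$ such that, along a subsequence, $\gamma_n\phi_{t_n}x$ and $\gamma_n[p,q]$ converge. The limit arc has width at most $C$ at all times, so $\kappa$ sends it to a point. Hence the distance from $\wt h(\phi_{t_n}x)$ to the orbit $\kappa(q)$ tends to zero. Thus horizontal leaves consist of forward asymptotic orbits. In the same way vertical leaves consist of backward asymptotic orbits.

For expansivity, choose $\eps>0$ and finitely many compact sets $B_j\subset\cN$ with two properties. Each $\eps$-ball lies in a translate of some $B_j$. Each $B_j$ lies over $\kappa(O_j)$, where $O_j$ is the saturated interior of a rectangle. Suppose that the orbits $\kappa(p)$ and $\kappa(q)$ are at Hausdorff distance less than $\eps$. For every $x\in p$ there are $\gamma$ and $j$ such that $\gamma x$ lies in the compact set $\wt h^{-1}(B_j)$ and $\gamma p,\gamma q\in O_j$. So $p$ and $q$ are opposite corners of a rectangle whose two sides at $p$ have width at $x$ bounded independently of $x$. These sides are neutral, and $\kappa(p)=\kappa(q)$.

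Finally, drop the Hausdorff assumption and suppose (iii). The lift of $h$ moves points a bounded distance. By compactness it sends orbit segments of length $1$ to segments of $\psi$-time bounded below. The lifted Anosov flow has Hausdorff orbit space and so satisfies \eqref{eq.proper}. Hence $\phi$ does too, and (B) gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro.main}]
An element of $\Gamma$ fixing $\kappa(p)$ preserves $Q_p$ and both orientations, so it fixes the corners of $Q_p$. Thus each of the infinitely many closed orbits of $\psi$ is the image of a closed leaf of $\cG$.

The points in the interior of a nondegenerate neutral vertical arc form an open $\Gamma$-invariant union of horizontal lines. This set misses the endpoints of the arcs $I'_p$, so it is empty if $\cF_1$ is minimal. The same holds with the foliations exchanged. If both are minimal, then every $Q_p$ is a point and $h$ is a homeomorphism.
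\end{proof}

\section{An example with a torus leaf}\label{s.example}

We spin the stable foliation of a hyperbolic attractor onto a boundary torus, and then take the double.

\begin{proof}[Proof of Theorem \ref{teo.example}]
\emph{The attractor.} B\'eguin, Bonatti and Yu \cite[Theorem 1.10]{BBY} show that every Morse--Smale foliation of the torus is homeomorphic to the entrance foliation of an orientable transitive attracting hyperbolic plug. Apply this to the suspension of an orientation preserving Morse--Smale diffeomorphism of the circle. We get a compact manifold $U$ with torus boundary $S$, and a vector field entering along $S$ whose maximal invariant set $\Lambda$ is a hyperbolic attractor. By structural stability we may take the vector field smooth. Its weak stable foliation fills $U$, and traces on $S$ a $C^1$ foliation $f^s$ homeomorphic to a suspension. So there is a smooth fibration of $S$ by circles transverse to $f^s$ \cite{Sc}. Let $R_t$ be a smooth circle action along the fibers, with generator $Y$.

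On $U$, let $\cF_1$ be the weak stable foliation. Let $\cF_2$ consist of the weak unstable leaves of $\Lambda$ and the forward saturations of the fibers. By the inclination lemma its tangent planes are continuous at $\Lambda$. It is a $C^{0,1+}$ foliation transverse to $\cF_1$.

\smallskip
\emph{Spinning.} Attach a collar $S\times[0,1]$ along $S=S\times\{0\}$, and extend both foliations as products over $S\times[0,1)$. Replace them by their images under
$$(x,s)\mapsto(R_{b(s)}x,s),$$
where $b$ is smooth, vanishes near $0$ and equals $1/(1-s)$ near $1$. This preserves $\cF_2$, which extends to the closed collar. The planes of $\cF_1$ are now spanned by $\partial_s+b'(s)Y$ and by a vector tangent to $S$ which is uniformly transverse to $Y$. They converge uniformly to $TS$ as $s\to1$. So we can add $T=S\times\{1\}$ as a leaf of $\cF_1$, and the foliations remain transverse. Let $M$ be the double along $T$.

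The only compact leaf of either foliation is $T$. Neither half of $M$ is a Reeb component, since the stable leaves of closed orbits are not planes. So both foliations are Reebless.

\smallskip
\emph{The Hausdorff property.} Apart from $T$, each leaf of $\cF_1$ is a copy of a full weak stable leaf, foliated by orbits. In its universal cover a strong stable curve is a global transversal. The same applies to the unstable leaves in the two attractors, and $T$ is foliated by circles. Each remaining leaf of $\cF_2$ is a cylinder meeting $T$ in one closed orbit. In its universal cover, with coordinates $(y,s)$ near $s=1$, the other orbits are the curves $y=y_0+1/|1-s|$ on either side. Any two orbits cross the transversal $\{y=n,\ |s-1|<\eps\}$ when $n$ is large. So every $\cG_L$ has Hausdorff leaf space, and so does $\wcG$ by (B).

\smallskip
\emph{Hyperbolicity.} An invariant transverse measure of $\cF_2$ has no atoms, since there are no compact leaves. The flow takes a strong stable arc through a point of $\Lambda$ to arbitrarily short arcs by holonomy, so this arc is null. Thus the support misses both attractors. But every leaf of $\cF_2$ accumulates on one of them. So there is no such measure, and $\cF_2$ has Gromov hyperbolic leaves by (A).

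\smallskip
\emph{The fundamental group.} A lifted leaf of $\Lambda$ has exponential area growth, lies in one lift of $U$, and meets each box at most once. Hence $\pi_1(U)$ has exponential growth, and $\pi_1(T)$ has infinite index in it. The amalgam $\pi_1(M)=\pi_1(U)*_{\pi_1(T)}\pi_1(U)$ therefore contains a nonabelian free group.
\end{proof}

\subsection{Further questions}
With compact leaves we have proved the quasigeodesic property but not a classification. The example suggests what one could look like.

\begin{question}
Under the hypotheses of Theorem \ref{teo.qg}, with Hausdorff leaf space, do the compact leaves cut $M$ into $I$-bundles and pieces obtained from hyperbolic plugs by blowing up and spinning?
\end{question}

\end{document}
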